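# The persistence length of a flexible polyelectrolyte and the Odijk–Skolnick–Fixman formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a freely jointed chain in $\mathbb R^3$ whose monomers repel through the screened Coulomb potential $\beta e^{-|x|/r}/|x|$. Whether the repulsion keeps such a chain straight over a length of order $r$ or of order $r^2$ is a long-disputed question in polymer physics. We prove the quadratic law, with its constant. Let $r\to\infty$ with $\beta$ bounded and $\beta\log r\to\lambda\in(0,\infty]$. Then a typical segment of a long chain, rescaled by $\ell_p=\beta r^2/(4v^2)$, converges in law to the Kratky–Porod worm-like chain. Here $v=v(\lambda)$ solves an explicit equation, and $v=1$ for every fixed $\beta>0$.

## 1. Introduction and summary

Let $\xi_1,\dots,\xi_N$ be independent uniform unit vectors in $\mathbb R^3$, called *bonds*. Denote their joint law by $\mathbb P_0$ and put $X_t=\xi_1+\dots+\xi_t$. The *Debye–Hückel chain* is the measure

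$$
d\mathbb P_N=\frac1{Z_N}\exp\Big\{-\beta\sum_{0\le i<j\le N}V(|X_j-X_i|)\Big\}\,d\mathbb P_0,\qquad V(s)=\frac{e^{-s/r}}s. \tag{1.1}
$$

It is a standard model of a flexible charged polymer in a salt solution, with coupling $\beta$ and screening length $r$. The chain has no rigidity of its own. We determine the rigidity that the repulsion gives it when $r$ is large.

### 1.1 The electrostatic persistence length

Odijk [1] and Skolnick and Fixman [2] computed the energy needed to bend a smooth line of charges with spacing $v$. They obtained the persistence length $\beta r^2/(4v^2)$. Khokhlov and Khachaturian [3] predicted that the same law holds for flexible chains, once $v$ accounts for their local crumpling.

The objection is that thermal fluctuations might soften the chain. Variational calculations of Barrat and Joanny [4] and of Ha and Thirumalai [5] gave a length linear in $r$ for flexible chains, as did the later analysis of Dobrynin [6]. Li and Witten [7], and the simulations in [8, 9], supported the quadratic law. The question was taken up again in 2026 by Rumyantsev, Gavrilov and Johner [10].

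These works use approximations or numerics. The closest rigorous work we know is that of Li and Mueller [11], who show that Brownian motion with *unscreened* Coulomb repulsion has linear size up to logarithms. We know of no rigorous determination of even the exponent of the persistence length.

### 1.2 Main result

Assume that

$$
r\to\infty,\qquad \beta=\beta(r)\text{ is bounded},\qquad \beta\log r\to\lambda\in(0,\infty]. \tag{1.2}
$$

If $\lambda=\infty$, put $v=1$. Otherwise let $v\in(0,1)$ be the unique solution of

$$
v=\coth(\lambda/v^2)-v^2/\lambda .
$$

Set

$$
\ell_p=\frac{\beta r^2}{4v^2},\qquad \kappa=\frac{\ell_p}{v}.
$$

Let $U$ be Brownian motion on the unit sphere, with generator half the Laplacian and uniform initial law. The *worm-like chain* [12] is $\gamma_s=\int_0^sU_u\,du$. Its persistence length is one, since $\mathbb E[U_0\cdot U_s]=e^{-s}$.

**Theorem 1.1.** *Assume (1.2), fix $T>0$, and let $N=N(r)\ge r^5$ be arbitrary. Sample the chain from $\mathbb P_N$, and independently sample $a$ uniformly from $\{0,\dots,N-\lceil T\kappa\rceil\}$. Then, in the uniform topology,*

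$$
\Big(\frac{X_{a+\lfloor s\kappa\rfloor}-X_a}{\ell_p}\Big)_{0\le s\le T}\Longrightarrow(\gamma_s)_{0\le s\le T}.
$$

*In particular, $\mathbb E|X_{a+\lfloor s\kappa\rfloor}-X_a|^2\sim2\ell_p^2\,(s-1+e^{-s})$ for $0<s\le T$.*

There is no upper bound on $N$, so one may let $N\to\infty$ first. For every fixed $\beta>0$ the persistence length is asymptotic to $\beta r^2/4$.

When $\lambda<\infty$ the chain is weakly charged and stays crumpled on small scales. For small $\lambda$ we have $v\approx(\lambda/3)^{1/3}$, so

$$
\ell_p\approx\tfrac14\,3^{2/3}\beta^{1/3}r^2(\log r)^{-2/3}.
$$

This is the Khokhlov–Khachaturian law with a logarithmic correction. We do not treat the regime $\beta\log r\to0$.

### 1.3 Outline of the proof

We first work with a bounded interaction of finite memory. Section 2 uses energy–entropy comparisons to show that this chain is nearly straight on the scale $r$.

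Section 3 sharpens this. The torque transmitted through a monomer has Gaussian tails, and a blow-up argument converts them into bounds on transverse fluctuations. The Gibbs variational principle then shows that the charge density is nearly constant.

In Section 4 we deduce that the curvature is the torque divided by $\kappa$, up to an error. Integration by parts turns the torque into a Laplacian on the sphere. The error is too large to be summed absolutely. It cancels because the chain quickly forgets its angle of twist about its own axis.

Section 5 shows that restoring the full interaction costs vanishing entropy per persistence length.

Several tools are borrowed. The blow-up argument follows the pattern of [13], the slow twist is of Mermin–Wagner type [14], and the concatenation of bridges goes back to [15].

## 2. A regularized chain and its coarse geometry

### 2.1 Notation and admissible measures

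Put

$$
L=\log r,\qquad n=rL^2,\qquad k_0=L^{11},\qquad b=L^{40}.
$$

We omit integer parts. Constants $c,C$ may depend on quantities held fixed as $r\to\infty$. Note that $c/L\le\beta\le C$.

Let $\Psi(y)=\sup_h\{hy-\log(h^{-1}\sinh h)\}$. Then $v$ is the unique minimizer on $(0,1]$ of $\varphi(y)=\Psi(y)/\lambda+1/y$, where the first term is omitted if $\lambda=\infty$. Since $\Psi(y)=O(y^2)$, we can fix $\theta>0$ such that, for large $r$,

$$
1/(4\theta)>\varphi(v)+1,\qquad \Psi(8\theta)/\beta\le\theta L/5. \tag{2.1}
$$

An interval $I=[s,t]$ has length $|I|=t-s$, bonds $\xi_{s+1},\dots,\xi_t$, chord $X_I=X_t-X_s$ and direction $\hat X_I=X_I/|X_I|$. We call it *short* if $|I|<k_0$.

Let $s_j=L^{-14}$ for $j<k_0$, and $s_j=\theta j$ otherwise. The potential $V(|x|)$ is a convex function of $|x|^2$. Let $V_j(x)$ equal $V(|x|)$ for $|x|\ge s_j$, and continue it along its tangent, in the variable $|x|^2$, for $|x|<s_j$. Then $0\le V_j(x)\le V(|x|)$ and

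$$
\nabla V_j(x)=-w_j(x)\,x,\qquad w_j(x)=w(|x|\vee s_j),\qquad w(s)=-V'(s)/s .
$$

For $j\ge k_0$,

$$
V_j+j|\nabla V_j|+j^2|\nabla^2V_j|+j^2w_j\le Cj^{-1}e^{-\theta j/2r}. \tag{2.2}
$$

For $j<k_0$ these quantities are at most $L^C$. The short intervals containing a given point have total energy at most $CL^{36}\le b$.

Write $V_J=V_{|J|}(X_J)$ and $w_J=w_{|J|}(X_J)$, and define

$$
H=\sum_{|J|\le n}V_J,\qquad d\widetilde{\mathbb P}_N=\widetilde Z_N^{-1}e^{-\beta H}\,d\mathbb P_0 .
$$

A probability measure is *admissible at $a$* if its density with respect to $\widetilde{\mathbb P}_N$ is a rotation invariant function $F(\xi_1,\dots,\xi_a)$.

**In Sections 2–4 we work under an arbitrary admissible measure.** We consider a window $[a,a+D]\subset[0,N]$ with $D=T\kappa$, and write $\mathcal W_p=[a+pn,\,a+D-pn]$. All estimates are uniform in $N$, $a$ and $F$.

An event is *negligible* if its probability is at most $e^{-L^{10}}$ for large $r$. Statements involving $o(\cdot)$ are proved for each fixed tolerance, and a diagonal argument then gives a deterministic rate.

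The *tension* on $I$ is

$$
\mathsf T_I=\sum_{J\supseteq I,\ |J|\le n}w_JX_J .
$$

By (2.2), for $I\subset I'$ with $k_0\le|I|\le|I'|\le r$,

$$
|\mathsf T_I|\le C+C\log(r/|I|),\qquad|\mathsf T_I-\mathsf T_{I'}|\le C+C\log(|I'|/|I|). \tag{2.3}
$$

Suppose that the bonds of such an $I$ are changed, giving a new chord $X_I'$. Then $\mathsf T_I$ changes by $O(1)$, and the total energy of the non-short intervals $J\not\subset I$ changes by

$$
-\mathsf T_I\cdot(X'_I-X_I)+O(|I|). \tag{2.4}
$$

Indeed, put $k=|I|$. The Taylor remainders for $J\supset I$ sum to at most $C\sum_{j\ge k}k^2j^{-2}$. The partly overlapping $J$ contribute at most $C\sum_j(j\wedge k)^2j^{-2}$.

The goal of this section is the following.

**Proposition 2.1.** *Outside a negligible event, the intervals $I\subset\mathcal W_1$ satisfy:*

*(a) $|X_I|\ge s_{|I|}$ if $|I|\le r$;*

*(b) $|X_I|=v|I|+o(r)$ uniformly in $|I|\le Kr$, for each fixed $K$;*

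*(c) $|\mathsf T_I|\ge\frac14\log(r/|I|)-C$ if $bL^2\le|I|\le r$.*

### 2.2 Resampling an interval

All intervals in the rest of this section lie in $\mathcal W_{1/2}$. Cut $[0,N]$ into a fixed grid of blocks $B$ of length $b$. For a unit vector $e$, set

$$
\Lambda(I)=\sum_B|X_{I\cap B}|,\qquad\Delta_e(I)=\Lambda(I)-e\cdot X_I,\qquad\Delta(I)=\Lambda(I)-|X_I| .
$$

The quantity $\Delta_e(I)$ is a sum over blocks of terms in $[0,2b]$. Hence

$$
\Delta_e(J)\le\Delta_e(I)+4b,\qquad\Delta(J)\le\Delta(I)+4b\qquad(J\subset I). \tag{2.5}
$$

Let $H_I=\sum_{J\subset I}V_J$.

**Lemma 2.2.** *Fix $\varepsilon>0$, $y\in(0,1)$ and $z\in[0,1)$. Outside a negligible event, every $I$ with $k_0\le k=|I|\le r$ satisfies*

$$
\frac{\Psi(z)}\beta+\frac{H_I-\mathsf T_I\cdot X_I}k\le\frac{\Psi(y)}\beta+\frac{\log k}y-y|\mathsf T_I|+\varepsilon L, \tag{2.6}
$$

*provided that either $z=0$, or $k=r$ and $\Lambda(I)\ge zk$.*

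*Proof.* Condition on the bonds outside $I$. Replace $\mathsf T_I$ by its value $\mathsf T$ at $X_I=0$, which changes it by $O(1)$. By (2.4), the conditional weight is proportional to

$$
\exp\{-\beta(H_I+H'-\mathsf T\cdot X_I+O(k))\},
$$

where $H'\ge0$ is the energy of the short intervals crossing an end of $I$.

To bound the normalizing constant, tilt the bonds of $I$ exponentially so that they have mean $y\mathsf T/|\mathsf T|$ (any direction will do if $\mathsf T=0$). This costs entropy $k\Psi(y)$. Let $S_j$ be the tilted walk.

Its steps have bounded density on the sphere, so $\mathbb E|x+S_1|^{-1}\le C/(1+|x|)$. Exponential concentration then gives $\mathbb E|S_j|^{-1}\sim1/(jy)$, and hence $\mathbb EH_I\le k(y^{-1}\log k+o(L))$.

The walk spends bounded expected time in each unit slab normal to its drift. So $\sum_{j\le k_0}\mathbb E|x+S_j|^{-1}\le C\log k_0$ uniformly in $x$, and $\mathbb EH'=o(kL)$. By Jensen's inequality, the normalizing constant is at least

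$$
\exp\{-k\Psi(y)-\beta k(y^{-1}\log k-y|\mathsf T|+o(L))\}.
$$

By isotropy, $\mathbb E_0e^{h|X_B|}\le C(1+hb)(h^{-1}\sinh h)^{b}$ for $h>0$. Hence $\mathbb P_0(\Lambda(I)\ge zr)\le e^{-r\Psi(z)+o(r)}$ when $k=r$.

It follows that (2.6) fails with probability at most $e^{-\varepsilon\beta Lk/2}$. A union bound over $I$ finishes the proof. ∎

**Lemma 2.3.** *Outside a negligible event the following hold.*

*(i) For fixed $K$ and $|I|\le Kr$, we have $\Lambda(I)=v|I|+o(r)$. If $I$ is cut into pieces $P$ with lengths in $[r^{1/4},2r^{1/4}]$, then $\sum_P\Delta(P)=o(r)$.*

*(ii) If $bL^2\le|I|\le r$ and $\log|I|+|\mathsf T_I|>L/10$, then $\Lambda(I)\ge4\theta|I|$.*

*Proof.* Let $k=|I|\le r$ and $y_0=\max(\Lambda(I)/k,4\theta)$. For $u\in[0,1]$,

$$
\frac1{u\vee\theta}\ge\frac2{y_0}-\frac u{y_0^2}+(u-y_0)^2 .
$$

For $bL\le j\le k/L$, the average of $|X_J|/j$ over $J\subset I$ of length $j$ is at most $y_0+o(1)$. Therefore

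$$
\frac{H_I}k\ge\frac{\log k}{y_0}+\sum_{bL\le j\le k/L}\frac1j\operatorname*{avg}_{|J|=j}\Big(\frac{|X_J|}j-y_0\Big)^2-o(L). \tag{2.7}
$$

Suppose $\Lambda(I)<4\theta k$. Use (2.6) with $z=0$, $y=8\theta$ and small $\varepsilon$. Together with (2.1) and (2.7), it gives $(\log k)/(8\theta)+4\theta|\mathsf T_I|\le2\theta L/5$. This proves (ii).

For (i), first take $k=r$, so that $|\mathsf T_I|\le C$. Apply (2.6) with $y$ close to $v$ and $z$ ranging over a fine finite grid, and compare with (2.7). By (2.1) and the uniqueness of the minimizer of $\varphi$, we get $\Lambda(I)=vr+o(r)$, and the sum in (2.7) is $o(L)$.

Consequently there is $j\in[\sqrt r,r/L]$ for which $|X_J|/j\to v$ in mean square over $J\subset I$ of length $j$. Let $I'\subset I$ be cut into pieces as in (i). Averaging the inequality $|X_J|\le\sum_{P\subset J}|X_P|+4r^{1/4}$ over $J\subset I'$ gives

$$
\Lambda(I')+o(r)\ge\sum_P|X_P|\ge v|I'|-o(r).
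$$

The same bound holds for the two components of $I\setminus I'$. Since $\Lambda(I)=vr+o(r)$, both inequalities are equalities up to $o(r)$. Longer intervals are handled by subdivision. ∎

### 2.3 Rotating pieces

**Lemma 2.4.** *(i) Outside a negligible event the following holds for all $q$. Cutting the chain at $q$ points of the window and rotating the pieces cannot lower $H$ by more than $CqL^{12}$.*

*(ii) Let consecutive pieces $P$, of lengths at least $b$ and with union $I$, be rotated so that their chords point in a common direction. Denote new quantities by primes. Then, for $J\subset I$,*

$$
|X'_J|\ge\Lambda(J)-\sum_{P:\,|P\cap J|>0}(\Delta(P)+4b).
$$

*Moreover,*

$$
\sum_{J\subset I}(V'_J-V_J)_+\le C\sum_P\sqrt{|P|(\Delta(P)+b)} .
$$

*Proof.* (i) For fixed cuts, the rotations preserve $F\,d\mathbb P_0$. On each orbit $\beta H$ is Lipschitz with constant $r^C$. Thus it is within $1$ of its minimum on a set of Haar measure at least $r^{-Cq}$. The probability that it exceeds the minimum by $qL^{11}$ is therefore at most $r^{Cq}e^{-qL^{11}}$. Now sum over the cuts.

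(ii) Project on the common direction and use (2.5). This gives the first bound. It also gives

$$
|X_J'|\ge|X_J|-\sum(\Delta(P)+4b),
$$

where the sum is only over the two pieces containing the ends of $J$. Intervals inside one piece keep their energy. Hence the loss charged to $P$ is at most

$$
Cb+C\sum_jj^{-2}\,(j\wedge|P|)\,\big(j\wedge(\Delta(P)+4b)\big)\le C\sqrt{|P|(\Delta(P)+b)}.\qquad∎
$$

*Proof of Proposition 2.1.* **Step 1: part (b).** Let $I_1,\dots,I_M$ be disjoint intervals of length $Ar$, with $A\ge1$. Suppose that they lie, with their $r$-neighbourhoods, in an interval $I_0$ of length $O(r)$. Let $P_\pm$ be the two *flanks* of length $Kr$ adjacent to $I_0$, where $K=0$ is allowed.

Cut $I_0$ as in Lemma 2.3(i), and align these pieces and the flanks. Move the two remaining arms of the chain rigidly with the outermost pieces.

Consider the $r^2$ intervals $J$ obtained by extending $I_m$ by less than $r$ on each side. They satisfy

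$$
|X_J'|\ge v|J|-o(r),\qquad|X_J|\le v|J|-\Delta(I_m)+o(r).
$$

Their total energy therefore drops by at least $c_A\Delta(I_m)-o(r)$.

An interval that leaves the aligned region can change its energy only if it contains an end of that region and has length at least $Kr$. By (2.2), such intervals cost at most $Cre^{-\theta K/2}$. Lemmas 2.3(i) and 2.4 now give

$$
c_A\sum_m\Delta(I_m)\le Cre^{-\theta K/2}+C\sum_\pm\sqrt{Kr\Delta(P_\pm)}+o(r), \tag{2.8}
$$

with $C$ independent of $A$, $K$ and $M$.

First use (2.8) without flanks. It shows that among any $M$ consecutive intervals of length $Kr$, one has $\Delta\le C_Kr/M+o(r)$. Given $I$ of length $Ar$, choose such intervals on both sides of it as flanks. Then (2.8) gives

$$
c_A\Delta(I)/r\le Ce^{-\theta K/2}+C_KM^{-1/2}+o(1).
$$

Let $r$, then $M$, then $K$ tend to infinity. We obtain $\Delta(I)=o(r)$. Part (b) follows from (2.5) and Lemma 2.3(i).

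**Step 2: part (c).** Let $bL^2\le|I|\le r$. Align the grid blocks of $I$ with $e=\mathsf T_I/|\mathsf T_I|$, merging incomplete blocks with their neighbours. Leave all other bonds unchanged. By (2.4) and Lemma 2.4,

$$
\Delta_e(I)\le C|I|/|\mathsf T_I|. \tag{2.9}
$$

Fix a large $K$, and then a much larger $K_1$. We show by downward induction on $|I|$ that $|\mathsf T_I|\ge\frac14\log(r/|I|)$ for $bL^2\le|I|\le r/K_1$.

For $|I|\ge r/(KK_1)$ this follows from (b). Indeed, the chords $X_J$ with $J\supset I$ and $|J|\le r$ are asymptotically parallel, and $s^2|V'(s)|\ge2/\mathrm e$ for $s\le r$.

For smaller $I$, let $I^+$ be the concentric interval of length $K|I|$, and let $e$ be the direction of $\mathsf T_{I^+}$. Consider $I\subset J\subset I^+$. The induction hypothesis, (2.3) and Lemma 2.3(ii) give $\Lambda(J)\ge4\theta|J|$. Also, (2.5) and (2.9) give $\Delta_e(J)\le\theta|J|$. Hence $e\cdot X_J\ge\frac34\Lambda(J)$, and

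$$
w_J\,e\cdot X_J\ge\tfrac12|J|^{-2}.
$$

The remaining intervals in $\mathsf T_I-\mathsf T_{I^+}$ have an end in $I^+$ and length at least $|I^+|/3$. They contribute at most a constant independent of $K$. Therefore

$$
|\mathsf T_I|\ge|\mathsf T_{I^+}|+\tfrac12\log K-C\ge|\mathsf T_{I^+}|+\tfrac14\log K .
$$

This closes the induction, which only uses intervals within distance $r$ of $I$.

**Step 3: part (a).** For $|I|\ge r/K_1$, use (b). For $bL^2\le|I|\le r/K_1$, use Step 2, (2.9) and Lemma 2.3(ii).

For $k_0\le|I|\le bL^2$, part (c) and (2.3) give $|\mathsf T_I|\ge L/5$. Then (2.6) with $z=0$ and $y=8\theta$ gives $\mathsf T_I\cdot X_I\ge4\theta|I||\mathsf T_I|$.

Finally, (2.6) gives $H_I\le CL^{12}$ when $|I|=k_0$. So no short interval has a chord shorter than $L^{-14}$. ∎

## 3. Transverse fluctuations and the charge density

### 3.1 Torques

Let $\mathsf e_1,\mathsf e_2,\mathsf e_3$ be the coordinate vectors. Let $\partial_t^\alpha$ generate the simultaneous rotation about $\mathsf e_\alpha$ of all bonds after $t$. The *torque* at $t$ is

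$$
M_t=(\beta\,\partial_t^\alpha H)_\alpha=\beta\sum_{i<t<j,\ j-i\le n}w_{[i,j]}\,(X_t-X_i)\times(X_j-X_t). \tag{3.1}
$$

For $s<t$ this gives

$$
M_s-M_t=\beta\sum_{|J|\le n}w_J\,X_J\times X_{J\cap[s,t]}. \tag{3.2}
$$

**Lemma 3.1.** *Outside a negligible event, all $s,t$ in the window with $0<t-s\le r$ satisfy*

$$
|M_t|\le L^C\sqrt r,\qquad|M_s-M_t|\le L^C\sqrt{t-s}.
$$

*Proof.* Rotate the bonds of $[s,t]$ through an angle $u$ about $\mathsf e_\alpha$. This preserves $F\,d\mathbb P_0$. Only intervals containing $s$ or $t$ change their energy. So the second derivative of $\beta H$ in $u$ is at most

$$
B=L^C+C\sum_{j\le n}j^{-1}\big(j\wedge(t-s)\big)\le L^C(t-s).
$$

Since $\mathbb Ee^{-\beta(H'-H)}=1$, we obtain $\mathbb E\exp\{-u(M_s^\alpha-M_t^\alpha)\}\le e^{u^2B/2}$ for all real $u$. Rotating all bonds after $t$ gives the same bound for $M_t^\alpha$, with $B=Cn$. Apply Chernoff's inequality and a union bound. ∎

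### 3.2 From torques to angles

**Proposition 3.2.** *Outside a negligible event, whenever $J\subset I\subset\mathcal W_{10}$ and $k_0\le|J|\le|I|\le10n$,*

$$
|X_I|\ge\theta|I|,\qquad|\hat X_J-\hat X_I|\le L^C|J|^{-1/2}. \tag{3.3}
$$

*Proof.* We argue deterministically from Proposition 2.1 and Lemma 3.1. Define the width

$$
W(I)=\min_{|e|=1}\max_{J\subset I}|X_J\times e|,
$$

and let $e_I$ be a minimizer. If two intervals $I,I'$ of length at most $r$ share a subinterval $J$ with $|J|\ge k_0$, then

$$
|e_I\times e_{I'}|\le\frac{W(I)+W(I')}{\theta|J|}. \tag{3.4}
$$

Let $d(I)$ be the distance from $I$ to the ends of $\mathcal W_1$, and put

$$
\omega(I)=1+re^{-d(I)/(5rL)},\qquad\Gamma_0=\max_{I\subset\mathcal W_1,\ |I|\le r}\frac{W(I)}{\omega(I)\sqrt{|I|}} .
$$

We claim that $\Gamma_0\le L^{C_0}$ for a sufficiently large constant $C_0$. Suppose that this fails along a sequence $r\to\infty$. Let $I$ be a maximizer, and put $\ell=|I|$, $e=e_I$ and $\Gamma=W(I)/\sqrt\ell$.

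Since $W(I)\le\ell$, we have $\ell\ge L^{2C_0}$ and $\omega(I)\le\sqrt r$. The latter implies $d(I)\ge5n/2$. Every $I'\subset\mathcal W_1$ of length at most $r$, within distance $z$ of $I$, satisfies

$$
W(I')\le2\Gamma e^{z/(rL)}\sqrt{|I'|}. \tag{3.5}
$$

**Step 1: $\ell\ge cr$.** Apply (3.2) with $s,t\in I$. The intervals $J\supseteq I$ contribute $\beta\,\mathsf T_I\times(X_t-X_s)$. Every other nonzero term has $s$ or $t$ in $J$, and an end of $J$ in $I$.

For a length $j\le\ell$ there are $O(j)$ such terms, and each cross product is $O(\Gamma j^{3/2})$. For $j>\ell$ there are $O(\ell)$ terms. Applying (3.4) along dyadic scales, and then along overlapping intervals of length $r$, bounds each of their cross products by

$$
C\Gamma j\sqrt\ell\,(1+j/r)\,e^{j/(rL)} .
$$

By (2.2), all these terms sum to $O(\beta\Gamma\sqrt\ell+L^C)$. Lemma 3.1 now yields $|\mathsf T_I|\,W(I)\le C\Gamma\sqrt\ell$. Thus $|\mathsf T_I|\le C$, and Proposition 2.1(c) gives $\ell\ge cr$.

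**Step 2: the limit equation.** Fix $t_0\in I$. Let $u_r(s)$ be the component normal to $e$ of

$$
(X_{t_0+sr}-X_{t_0})/(\Gamma\sqrt r).
$$

By (3.4) and (3.5), $u_r$ is $\frac12$-Hölder on $[s,s+1]$ with constant $C(1+|s|)e^{|s|/L}$. A subsequence therefore converges locally uniformly to a function $u$ of at most quadratic growth.

Divide the part of (3.1) normal to $e$ by $\beta\Gamma\sqrt r$. The left side tends to zero by Lemma 3.1. On the right, lengths below $\varepsilon r$ contribute $O(\sqrt\varepsilon)+o(1)$, and (2.2) controls the tails. For the remaining terms, Proposition 2.1(b) identifies the chord lengths and their components along $e$. In the limit,

$$
\int_0^\infty\!\!\int_0^\infty g(p+q)\,\big[p\,u(s+q)+q\,u(s-p)-(p+q)u(s)\big]\,dp\,dq=0
$$

for all $s$, where $g(x)=x^{-3}(1+vx)e^{-vx}$.

The Fourier symbol of this operator is

$$
2\iint g(p+q)\,p\,(\cos kq-1)\,dp\,dq .
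$$

It is smooth, negative for $k\ne0$, and vanishes to exactly second order at $0$. Hence $u$ is affine. Tilting $e$ by the corresponding slope shows that $W(I)=o(\Gamma\sqrt r)$. This contradicts Step 1 and proves the claim.

**Step 3: conclusion.** We now have $W(I)\le2L^{C_0}\sqrt{|I|}$ for $I\subset\mathcal W_6$ with $|I|\le r$.

For $|I|\le r$, pass from $J$ to $I$ through nested intervals whose lengths grow by the factor $1+\theta/2$. Successive chords make an acute angle. At length $j$ its sine is at most $L^C/\sqrt j$. Summing gives (3.3).

For longer $I$, use in addition $O(L^2)$ overlapping intervals of length $r$, together with Proposition 2.1(b). ∎

### 3.3 The charge density is nearly constant

Write $y_J=|X_J|/|J|$. By (3.3), $|X_J|-\hat X_I\cdot X_J\le L^C$ for $J\subset I$. Thus, for $r^{1/4}\le m\le|I|\le10n$,

$$
y_I=\operatorname*{avg}_{J\subset I,\ |J|=m}y_J+O\big(m/|I|+L^C/m\big). \tag{3.6}
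$$

Let $\langle\cdot\rangle_j$ denote expectation combined with averaging over $J\subset\mathcal W_{10}$ of length $j$. Define the deterministic numbers

$$
v_r=\langle y\rangle_{r^{1/4}},\qquad\sigma_j^2=\langle(y-v_r)^2\rangle_j .
$$

By (3.6) and Proposition 2.1(b), $v_r\to v$.

**Proposition 3.3.** *For every $A$, $\sigma_{r^{3/4}}=O(L^{-A})$.*

*Proof.* Let $\mu$ be a large fixed power of $L$. Let $\sqrt r\le m\le r^{3/4}$ and $\ell=\mu^2m$. Our measure minimizes

$$
\mathrm{Ent}(\,\cdot\mid\nu)+\beta\,\mathbb EH ,
$$

where $\nu$ is the normalization of $F\,d\mathbb P_0$. We construct a competitor.

Let $Q$ be the law of the bonds of a uniformly placed interval of length $\ell$ in $\mathcal W_{10}$. It is rotation invariant. Fill $\mathcal W_{10}$ with independent samples of $Q$, each conditioned to have its chord within angle $1/r$ of $\mathsf e_1$. Leave between $\ell$ and $2\ell$ bonds uniform. Sample the two outer parts of the chain independently from their original marginals.

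Entropy relative to a product measure is superadditive, and it is convex. Apply superadditivity to each grid of mesh $\ell$, and average over the grids. This shows that the competitor's entropy exceeds the original one by at most the cost of the conditioning, which is $CLD/\ell$.

We next compare energies per monomer. Boundary effects are $O(nL^C/D)$.

Intervals of length $j\le\mu m$ inside a block have the same averaged law as before, up to boundary effects. Those crossing a junction cost $O(1/\mu)$ in total.

For $j>\mu m$, formula (3.6) holds under both measures with error $O(1/\mu)$, outside events of superpolynomially small probability. For the competitor this uses the alignment of its blocks. Hence $\langle y\rangle_j=v_r+O(1/\mu)$ under both measures.

The competitor's mean square deviation at such a length is at most $\sigma_m^2+C/\mu$. For $j>\mu^2\ell$ it is at most $C/\mu$, by independence of the blocks.

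Now expand the potential in $y$ about $v_r$. The linear terms contribute $O(L/\mu)$. The remainder is at most $Cj^{-1}(y-v_r)^2$. On the event (3.3) it is nonnegative, and for $j\le r$ it is at least $cj^{-1}(y-v_r)^2$. Minimality therefore gives

$$
\sum_{\mu m<j\le r}\frac{\sigma_j^2}j\le C\sigma_m^2\log\mu+\frac{CL}\mu .
$$

Fix an integer $q$, and put $m'=mr^{1/(4q)}$. By (3.6), $\sigma_{m'}^2\le\sigma_j^2+C/\mu$ for $\mu m<j\le m'/\mu$. Hence

$$
\sigma_{m'}^2\le C_q\,\frac{\log\mu}L\,\sigma_m^2+\frac{C_q}\mu .
$$

Iterate $q$ times from $m=\sqrt r$. Both $q$ and the power defining $\mu$ are arbitrary, so the result follows. ∎

For $t\in\mathcal W_{20}$, define

$$
\eta_t=r^{-1/5}+r^{-1}\max_{I\subset[t-2n,t+2n]}\big|\,|X_I|-v_r|I|\,\big| .
$$

By (3.6) with $m=r^{3/4}$ and Proposition 3.3,

$$
\operatorname*{avg}_{t\in\mathcal W_{20}}\mathbb E\eta_t=O(L^{-A})\quad\text{for every }A. \tag{3.7}
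$$

## 4. Identification of the tangent process

### 4.1 Torque and curvature

Define

$$
\mathsf J_m=\sum_{j=m+1}^n(j-m)\,w(v_rj),\qquad\Omega(z)=\sum_{m\ge1}\mathsf J_m(m-|z|)_+,\qquad Y_t=\sum_i\Omega(i-t)\,\xi_i .
$$

Counting the coefficient of each bond gives

$$
Y_{t+1}-Y_t=\sum_{p,q\ge1,\ p+q\le n}w(v_r(p+q))\,\big[p(X_{t+q}-X_t)-q(X_t-X_{t-p})\big]. \tag{4.1}
$$

We have $\Omega(0)=O(r)$. Since $w(s)=s^{-3}(1+s/r)e^{-s/r}$, we also have

$$
\bar\Omega:=\sum_z\Omega(z)=\sum_mm^2\mathsf J_m\sim\frac1{12}\int_0^\infty j^4w(vj)\,dj=\frac{r^2}{4v^5}.
$$

Thus $\kappa_r:=\beta v_r^2\bar\Omega\sim\kappa$. The smoothed tangent is

$$
\tau_t=\frac{Y_t}{\max(|Y_t|,\,v_r\bar\Omega/2)} .
$$

**Lemma 4.1.** *Outside a negligible event, for $t\in\mathcal W_{20}$, the vector $\tau_t$ is a unit vector within $L^Cr^{-1/2}$ of $\hat X_{[t-2n,t+2n]}$. Moreover,*

$$
\partial_t^\alpha\tau_t=\tfrac12\,\mathsf e_\alpha\times\tau_t+O(\eta_t), \tag{4.2}
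$$

$$
\tau_t\times(\tau_{t+1}-\tau_t)=M_t/\kappa_r+O\big(L^Cr^{-3/2}\sqrt{\eta_t}\big). \tag{4.3}
$$

*Proof.* The vector $Y_t$ is a positive combination of chords, with total weight $\Omega(0)$. So (3.3) and Proposition 2.1(b) give the first assertion. In the same way,

$$
|Y_t|=v_r\bar\Omega\,(1+O(\eta_t)),\qquad\sum_{i>t}\Omega(i-t)\xi_i=\tfrac12Y_t+O(r^2\eta_t).
$$

These imply (4.2).

Consider a term of (3.1) with arms of $p$ and $q$ bonds, and put $j=p+q$. Decompose both arms along $\tau_t$ and normal to it. The normal parts are at most $L^C\sqrt j$, so their mutual cross products contribute $O(L^C)$ in total.

Replace the axial parts by $v_rp$ and $v_rq$, and the weight by $w(v_rj)$. The total error is at most

$$
L^C\sum_{j\le n}j^{-1/2}\min(1,r\eta_t/j)\le L^C\sqrt{r\eta_t}.
$$

By (4.1), what remains is

$$
\beta v_r\,\tau_t\times(Y_{t+1}-Y_t)=\beta v_r|Y_{t+1}|\;\tau_t\times(\tau_{t+1}-\tau_t).
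$$

Together with Lemma 3.1, this proves (4.3). ∎

### 4.2 Loss of memory of the twist angle

Fix $m$. Let $\rho(e)$ be the generator of rotations about $e$ acting on $(\mathbb R^3)^{\otimes m}$. It is antisymmetric, and for $|e|=1$ its eigenvalues lie in $i\mathbb Z$.

Call a tensor-valued function of the bonds *covariant* if it commutes with rotations. Let $\mathcal F_t=\sigma(\xi_i:i>t)$ and $e_t=\hat X_{[t,t+n]}$.

**Lemma 4.2.** *Let $\Phi$ be a bounded covariant function of the bonds up to $s\ge a$, and let $\Phi_t=\mathbb E[\Phi\mid\mathcal F_t]$. There is a constant $C_1$ such that, for $t\in\mathcal W_{15}$ with $t\ge s+rL^{C_1}$,*

$$
\|\rho(e_t)\Phi_t\|_2\le L^Cr^{-1/2}.
$$

*Proof.* Since $H$ has memory $n$, for $t\ge s$ the covariant function $\Phi_t$ depends only on the bonds of $[t,t+n]$.

Let $t'=t+2n$ and $e=e_{t'}$, and condition on $\mathcal F_{t'}$. Let $\phi_i$ equal $1$ for $i\le t+n$ and $0$ for $i\ge t'$, with linear interpolation between. Let $G$ generate the flow that rotates each $\xi_i$ about $e$ at rate $\phi_i$. This flow preserves $F\,d\mathbb P_0$ and the conditioning. Put $\Xi=\beta GH$.

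We estimate $G\Xi$ on the event (3.3). There all chords in $[t,t+3n]$ have components normal to $e$ of size at most $u=L^C\sqrt r$.

For an interval $J$ of length $j$, subtract from $\phi$ its value at one end of $J$. This does not affect $|X_J|$. The first two derivatives of $X_J$ along the flow are then normal to $e$. By summation by parts, they are at most $Cuj/n$ and $Cu(j/n)^2$. Thus

$$
|G^2V_J|\le L^Cj^{-3}(uj/n)^2 .
$$

Only $O(n)$ intervals of each length contribute, so $|G\Xi|\le L^C$. Off the event (3.3), we still have $|G\Xi|\le r^C$. Integration by parts gives

$$
B:=\mathbb E[\Xi^2\mid\mathcal F_{t'}]=\mathbb E[G\Xi\mid\mathcal F_{t'}]\le L^C,
$$

except with superpolynomially small probability.

Let $R=\rho(e)\Phi_t$ and $\bar R=\mathbb E[R\mid\mathcal F_{t'}]=\rho(e)\Phi_{t'}$. Covariance gives $GR=\rho(e)R$. Hence

$$
\mathbb E[(R-\bar R)\,\Xi\mid\mathcal F_{t'}]=\rho(e)\bar R .
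$$

Since $\bar R$ lies in the range of $\rho(e)$, we have $|\rho(e)\bar R|\ge|\bar R|$. Cauchy–Schwarz therefore yields

$$
(1+1/B)\,|\bar R|^2\le\mathbb E[\,|R|^2\mid\mathcal F_{t'}].
$$

Also $|e_t-e_{t'}|\le L^Cr^{-1/2}$ by (3.3). Consequently

$$
\|\rho(e_{t'})\Phi_{t'}\|_2\le(1-L^{-C})\,\|\rho(e_t)\Phi_t\|_2+L^Cr^{-1/2}.
$$

Iterating within $\mathcal W_{10}$ proves the lemma. ∎

### 4.3 Convergence to spherical Brownian motion

**Proposition 4.3.** *Let $T'<T$, and let $e$ be a covariant unit vector determined by the bonds up to $a+1$. The processes $(\tau_{a+20n+s\kappa})_{0\le s\le T'}$ are tight in the uniform topology. In every joint subsequential limit $(e,U)$, the vector $U_0$ is uniform, and conditionally on $(e,U_0)$ the process $U$ is spherical Brownian motion.*

*Proof.* **Step 1: the generator.** Let $\Phi$ be as in Lemma 4.2, and let $t\ge s+rL^{C_1}+2n$.

Let $\zeta_t$ be the part normal to $\tau_t$ of the error in (4.3), with $\zeta_t=0$ if $|\tau_t|<1$. It is $\mathcal F_{t-2n}$-measurable. Outside a negligible event,

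$$
\tau_{t+1}^{\otimes m}-\tau_t^{\otimes m}=\rho(M_t/\kappa_r+\zeta_t)\,\tau_t^{\otimes m}+O(L^Cr^{-3}).
$$

All quantities here are bounded by $r^C$, so negligible events can be ignored in expectations.

Write $\zeta_t=\tau_t\times\zeta_t'$ with $|\zeta'_t|=|\zeta_t|$. Since $\rho(\tau_t)\tau_t^{\otimes m}=0$, the commutation relations give

$$
\rho(\zeta_t)\tau_t^{\otimes m}=\rho(\tau_t)\rho(\zeta'_t)\tau_t^{\otimes m}.
$$

Condition on $\mathcal F_{t-2n}$ and use Lemmas 4.1 and 4.2 to obtain

$$
\big|\mathbb E\langle\Phi,\rho(\zeta_t)\tau_t^{\otimes m}\rangle\big|\le C\|\rho(\tau_t)\Phi_{t-2n}\|_2\,\|\zeta_t\|_2\le\varepsilon_t:=L^Cr^{-2}(\mathbb E\eta_t)^{1/2}.
$$

By (3.7), $\sum_t\varepsilon_t=O(L^{-A})$ for every $A$.

For the main term, use the integration by parts formula $\mathbb E[fM_t^\alpha]=\mathbb E[\partial_t^\alpha f]$. Since $\partial_t^\alpha\Phi=0$, (4.2) gives

$$
\mathbb E\langle\Phi,\tau_{t+1}^{\otimes m}-\tau_t^{\otimes m}\rangle=\frac1{2\kappa_r}\,\mathbb E\langle\Phi,\mathcal C\tau_t^{\otimes m}\rangle+O(\varepsilon_t),\qquad\mathcal C=\sum_\alpha\rho(\mathsf e_\alpha)^2 .
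$$

The matrix $\mathcal C$ acts on the function $\tau\mapsto\tau^{\otimes m}$ as the spherical Laplacian. It commutes with rotations, so $e^{u\mathcal C}\Phi$ is again covariant. Telescoping gives, for $t'>t$,

$$
\mathbb E\langle\Phi,\tau_{t'}^{\otimes m}\rangle=\mathbb E\big\langle\Phi,e^{(t'-t)\mathcal C/2\kappa_r}\tau_t^{\otimes m}\big\rangle+O\Big(\sum_{t\le i<t'}\varepsilon_i\Big). \tag{4.4}
$$

**Step 2: finite-dimensional laws.** Over $rL^C$ bonds, $\tau$ moves by at most $L^Cr^{-1/2}$. So the gap between $s$ and $t$ disappears in the limit.

By isotropy, the joint moment tensors of $e,\tau_{t_1},\dots,\tau_{t_k}$ are determined by their pairings with invariant tensors. Each such pairing has the form $\mathbb E\langle\Phi,\tau_{t_k}^{\otimes m}\rangle$, with $\Phi$ a covariant function of the earlier variables. Thus (4.4) identifies the limiting transition kernel. Isotropy also makes $U_0$ uniform.

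**Step 3: tightness.** Apply (4.4) to the polynomial $(1-\tau_s\cdot\tau)^2$. It gives

$$
\mathbb E|\tau_{s+k}-\tau_s|^4\le C(k/\kappa)^2+L^Cr^{-2}+C\sum_{s\le t<s+k}\varepsilon_t .
$$

For each dyadic $k\in[n,\delta\kappa]$, apply Markov's inequality on a grid of mesh $k$, with threshold $(k/\kappa)^{1/8}+L^{-2}$. The total failure probability is at most $C\sqrt\delta+o(1)$. Outside this event, chaining bounds the modulus of continuity at scale $\delta\kappa$ by $C\delta^{1/8}+o(1)$. ∎

We also record a consequence of Proposition 2.1(b), (3.3) and Lemma 4.1. Outside a negligible event,

$$
X_J=v\sum_{t\in J}\tau_t+o(|J|)\qquad(J\subset\mathcal W_{20},\ |J|\ge r). \tag{4.5}
$$

## 5. Restoring the full interaction: proof of Theorem 1.1

### 5.1 Bridges of the worm-like chain

**Lemma 5.1.** *Let $M$ be large and $e\cdot U_0\ge1/2$. With probability at least $e^{-C\sqrt M}$, where $C$ is absolute, the curve $\gamma$ is injective on $[0,M]$, $e\cdot U_M>3/4$, and*

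$$
e\cdot\gamma_0<e\cdot\gamma_s<e\cdot\gamma_M\qquad(0<s<M).
$$

*Proof.* Injectivity holds almost surely. By Hörmander's theorem [16], the diffusion $(\gamma,U)$ has transition densities, because its noise fields and their brackets with the drift span the tangent space of $\mathbb R^3\times S^2$.

Fix rationals $p<q$ and condition on $U$ outside $(p,q)$. Then $\gamma_q-\gamma_p$ has a density. The values of it for which $\gamma[0,p]$ meets $\gamma[q,M]$ form a Lipschitz image of a rectangle, which is a null set.

Next, $e\cdot(U_s+\gamma_s)$ is a martingale with bracket at most $s$. So with probability at least $1/2$, the height $e\cdot\gamma$ stays within $2\sqrt M$ of its starting value during a period of length at most $M$.

Require this in the middle of $[0,M]$. Require $e\cdot U>1/4$ during the first and last $20\sqrt M$ units of time, allowing one unit of time to turn before the last stretch. Finally require $e\cdot U_M>3/4$. These requirements together have probability at least $e^{-C\sqrt M}$, and they imply the claim. ∎

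### 5.2 The entropy cost

**Proposition 5.2.** *For $N\ge r^5$, $\mathrm{Ent}(\mathbb P_N\mid\widetilde{\mathbb P}_N)=o(N/\kappa)$.*

*Proof.* The true energy is at least $H$. So the entropy is at most $\log(\widetilde Z_N/Z_N)$, and it suffices to bound $Z_N$ from below.

Fix a large $M$. Put $t_p=pM\kappa$, $e=\xi_1$ and $\delta=L^{-1/2}$. Work under $\widetilde{\mathbb P}=\widetilde{\mathbb P}_{N'}$, where $N'=N+6M\kappa$. For $p\ge1$, let $\mathcal B_p$ be the event that:

1. $|X_J|\ge s_{|J|}$ for all $J\subset[t_p-n,t_{p+1}]$ with $|J|\le n$;
2. $|X_J|\ge\delta|J|$ for all $J\subset[t_p,t_{p+1}]$ with $|J|\ge n$;
3. $e\cdot X_J\ge\delta|J|$ for all $J\subset[t_p,t_{p+1}]$ with $|J|\ge r$ that contain $t_p$ or $t_{p+1}$;
4. $e\cdot\hat X_{[t_{p+1}-r,\,t_{p+1}]}\ge2/3$.

Let $\mathcal G_{-1}$ be the whole space, let $\mathcal G_0$ be condition 4 for $p=0$, and let $\mathcal G_p=\mathcal G_{p-1}\cap\mathcal B_p$. Conditioning on $\mathcal G_{p-1}$ gives a measure admissible at $t_p$.

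We claim that, for large $r$ and $0\le p\le q:=\lceil N/(M\kappa)\rceil$,

$$
\widetilde{\mathbb P}(\mathcal G_p\mid\mathcal G_{p-1})\ge c_M:=\tfrac12e^{-C\sqrt M}. \tag{5.1}
$$

For $p=0$ this follows from Proposition 4.3.

Assume (5.1) for $p-1$. Under $\widetilde{\mathbb P}(\cdot\mid\mathcal G_{p-2})$, Proposition 2.1, (3.3), Lemma 4.1 and (4.5) hold in the window $[t_{p-1},t_{p+3}]$ outside a negligible event. Given $\mathcal G_{p-1}$, they therefore fail with probability at most $e^{-L^{10}}/c_M$.

These estimates imply condition 1. They also show that the tangent changes by $o(1)$ between $t_p-r$ and $t_p+20n$.

Now apply Proposition 4.3 to the measure conditioned on $\mathcal G_{p-1}$. Every limit has $e\cdot U_0\ge2/3$. On the event of Lemma 5.1, the limit is an injective $C^1$ curve of unit speed. The limiting ratios corresponding to conditions 2 and 3 are then bounded below by a positive random constant.

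Since $\delta\to0$, uniform convergence and (4.5) give (5.1). The argument applies along any sequence of indices $p$, so the threshold on $r$ does not depend on $p$.

On $\mathcal G_q$, every $J\subset[t_1,t_{q+1}]$ with $|J|\le n$ has $V_J=V(|X_J|)$. Every longer $J$ has $|X_J|\ge\delta|J|-4r$, by conditions 2 and 3. Since $\delta n=rL^{3/2}$, the true energy of this part of the chain is at most $H+Nr^{-3}$.

This part has at least $N$ bonds, so

$$
Z_N\ge c_M^{\,q+1}\,e^{-\beta Nr^{-3}}\,\widetilde Z_{N'} .
$$

The regularized energy per monomer is at most $L^C$, so $\widetilde Z_{N'}\ge e^{-r^2L^C}\widetilde Z_N$. Since $N\ge r^5$, we conclude that

$$
\limsup\frac\kappa N\log\frac{\widetilde Z_N}{Z_N}\le\frac C{\sqrt M}.
$$

Let $M\to\infty$. ∎

### 5.3 Conclusion

*Proof of Theorem 1.1.* Let $D=(T+1)\kappa$. Let $\mathbb P^{(a)}$ be the law that samples the first $a$ bonds from $\mathbb P_N$, and the rest from the conditional law under $\widetilde{\mathbb P}_N$. It is admissible at $a$.

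Let $h_a$ be the entropy of $\mathbb P_N$ relative to $\mathbb P^{(a)}$ on the first $a+D$ bonds. Apply the chain rule along each grid of mesh $D$, and then use Proposition 5.2:

$$
\sum_{a=0}^{N-D}h_a\le D\,\mathrm{Ent}(\mathbb P_N\mid\widetilde{\mathbb P}_N)=o(N).
$$

By Pinsker's inequality, the laws of the segment $[a,a+D]$ under $\mathbb P_N$ and under $\mathbb P^{(a)}$ are within $o(1)$ in total variation, on average over $a$. The positions $a>N-D$ form a vanishing fraction.

Under $\mathbb P^{(a)}$, Proposition 4.3 and (4.5) show that the segment, divided by $v\kappa=\ell_p$, converges to $\gamma$. The convergence is uniform in $a$, and the first $20n$ bonds contribute $o(\ell_p)$. This proves the convergence in law.

The rescaled segment is bounded by $T/v$, so second moments converge too. Finally,

$$
\mathbb E|\gamma_s|^2=\int_0^s\!\!\int_0^se^{-|u-u'|}\,du\,du'=2(s-1+e^{-s}).\qquad∎
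$$
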